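\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\git}{\mathbin{/\mkern-5mu/}}
\newcommand{\sll}[1]{\mkern-4mu\mathbin{/\mkern-5mu/}_{\mkern-4mu{#1}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{\mathit{IH}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\uu}{\mathrm{u}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
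\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\numberwithin{equation}{section}

\title[Abelianization of intersection cohomology]{Abelianization of the intersection cohomology of symplectic quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the intersection cohomology of a symplectic quotient by a compact connected Lie group is the Weyl-antiinvariant part of the intersection cohomology of the quotient by a maximal torus. The singularities may be arbitrary; we ask only that a generic point of the level set have finite stabilizer. This extends the abelianization theorem of Ellingsrud--Str{\o}mme, Brion, and Martin from orbifolds to stratified symplectic spaces. We also prove Kirwan surjectivity in intersection cohomology for every compact Hamiltonian space. The abelianization theorem holds for quotients of singular varieties as well, and it gives a combinatorial formula for the intersection Betti numbers of linear quotients.
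\end{abstract}

\maketitle

\section{Introduction}

Consider a compact connected Lie group $G$ and a Hamiltonian $G$-space $M$ with moment map $\mu:M\longrightarrow\g^*$. Each $\xi\in\g^*$ determines a symplectic quotient
$$M\sll{\xi}G\coloneqq\mu^{-1}(\xi)/G_\xi,$$
which is a stratified symplectic space \cite{SL}. To \emph{abelianize} this space is to recover it, or its invariants, from a quotient by a torus. Crooks and Weitsman \cite{CW} use Gelfand--Cetlin systems to do so at generic levels, where $G_\xi$ is itself a torus; see \cite{CP,GJS,KMV} for related work.

At the other extreme is the level $0$. It produces the quotients of geometric invariant theory, and every other level reduces to it by the shifting trick. The classical abelianization theorem at this level is cohomological. Let $T\subset G$ be a maximal torus with Weyl group $W$, and let $\uu$ be the number of positive roots. If $G$ and $T$ act with finite stabilizers on their respective zero levels, then
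\begin{equation}\label{Equation: Martin}
H^{k+2\uu}(M\sll{0}T)^{\sgn}\cong H^k(M\sll{0}G)
\end{equation}
with rational coefficients, where $\sgn$ denotes the part on which $W$ acts by the sign character. In its various forms, this is due to Ellingsrud--Str{\o}mme \cite{ES}, Brion \cite{Brion}, and Martin \cite{Martin}. The assumption on stabilizers excludes every moduli problem with strictly semistable objects. Our goal is to remove it, replacing cohomology by middle-perversity intersection cohomology $\IH^*$.

Binary forms show what to expect. Let $G=\operatorname{SU}(2)$ and $M=\PP(\operatorname{Sym}^{2m}\C^2)$, with $m\geq2$. The space $M\sll{0}T$ is a projective cone over an orbifold that has the same cohomology groups as $\PP^{m-1}\times\PP^{m-1}$, with $W$ exchanging the factors. One finds that $H^2(M\sll{0}T)^{\sgn}=0$, so \eqref{Equation: Martin} fails already for $k=0$. On the other hand, $\IH^{2k+2}(M\sll{0}T)^{\sgn}$ has dimension $\lfloor k/2\rfloor+1$ for $0\leq k\leq m-2$. These are the intersection Betti numbers of the moduli space of binary forms below its middle degree \cite{KirwanIH}.

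\subsection{Main result}
The following statement summarizes our results for compact $M$.

\begin{theorem*}
Let $G$ be a compact connected Lie group, and let $M$ be a compact connected Hamiltonian $G$-space with moment map $\mu$.
\begin{itemize}
\item[\textup{(i)}] If some point of $\mu^{-1}(0)$ has finite stabilizer, then there are canonical isomorphisms
$$\IH^{k+2\uu}(M\sll{0}T)^{\sgn}\cong\IH^k(M\sll{0}G),\qquad k\in\mathbb{Z}.$$
They multiply the intersection form by $(-1)^{\uu}|W|h$, where $h$ is the order of the image in the adjoint group of a generic stabilizer on $\mu^{-1}(0)$.
\item[\textup{(ii)}] With no assumption on stabilizers, $\IH^*(M\sll{0}G)$ is a direct summand of $H^*_G(\mu^{-1}(0))$, and the resulting Kirwan map $H_G^*(M)\longrightarrow\IH^*(M\sll{0}G)$ is surjective.
\end{itemize}
\end{theorem*}

Some hypothesis is needed in (i), as one sees by taking $M$ to be a point. Part (i) comes from an isomorphism of complexes of sheaves, for which $M$ need not be compact (Theorem \ref{Theorem: Abelianization}). It has versions at every level $\xi$ (Corollary \ref{Corollary: Levels}) and for quotients of singular varieties (Theorem \ref{Theorem: Singular}). When $M$ is a representation, $M\sll{0}T$ is a toric variety. We thereby express the intersection Betti numbers of nonabelian linear quotients in terms of one polyhedron with a $W$-action (Theorem \ref{Theorem: Linear}).

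For projective varieties, Kirwan \cite{KirwanIH} computes the intersection cohomology of a quotient through a sequence of blow-ups, and (ii) is due to Kirwan and Woolf \cite{KirwanIH,Woolf}. More direct descriptions are known when the slice representations are suitably balanced or symmetric. These are due to Kiem \cite{Kiem}, Jeffrey--Kiem--Kirwan--Woolf \cite{JKKW}, Meinhardt--Reineke \cite{MR}, Hennecart \cite{Hennecart}, and Bu--Davison--Ib\'a\~nez N\'u\~nez--Kinjo--P\u{a}durariu \cite{BDIKP}. We impose no such condition, and to our knowledge (i) is new even for projective spaces. In the symplectic category, Lerman--Tolman \cite{LT} treat circle actions, and Kiem--Woolf \cite{KW} construct a Kirwan map for all compact groups. We know of no earlier proof of (ii) in this generality.

The proof of (i) rests on the natural map $\rho:M\sll{0}T\longrightarrow M/G$ to the orbit space. This map is not algebraic, but it is proper. The antiinvariant part of the direct image of the intersection complex is therefore self-dual. We show that it is supported on $M\sll{0}G$, and that there it agrees locally with a direct image under an \emph{affine} morphism. Artin's vanishing theorem then gives the support axiom for an intersection complex, and self-duality gives the cosupport axiom.

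\subsection{Organization}
Section \ref{Section: Background} collects the facts that we use about sheaves and quotients. Section \ref{Section: Splitting} proves (ii) at the level of sheaves. This is used in Section \ref{Section: Abelianization} to prove (i). Singular varieties are treated in Section \ref{Section: Singular}, and linear quotients in Section \ref{Section: Linear}.

\section{Background and conventions}\label{Section: Background}
We fix notation in \ref{Subsection: Lie} and \ref{Subsection: Sheaves}. The comparison between symplectic and algebraic quotients is recalled in \ref{Subsection: Algebraic} and \ref{Subsection: Local}.

\subsection{Lie groups and moment maps}\label{Subsection: Lie}
Write $G_\C$ and $T_\C$ for the complexifications of $G$ and $T$. We use an invariant inner product to regard $\ft^*$ as a subspace of $\g^*$. The group $W$ acts on the left of $T\backslash G$, and $H^*(T\backslash G)^{\sgn}$ is the one-dimensional space $H^{2\uu}(T\backslash G)$. We fix an orientation of $T\backslash G$ once and for all.

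Given a $G$-space $M$ with an equivariant map $\mu:M\longrightarrow\g^*$, let $\mu_T$ be the composite of $\mu$ with the restriction $\g^*\longrightarrow\ft^*$. We will always write
$$Z\coloneqq\mu^{-1}(0),\qquad Z_T\coloneqq\mu_T^{-1}(0),\qquad X\coloneqq Z/G,\qquad X_T\coloneqq Z_T/T.$$
The group $W$ acts on $X_T$, and the natural map
$$\rho:X_T\longrightarrow M/G$$
is proper and $W$-invariant. The subset $X\subset M/G$ is closed, and $\rho^{-1}(X)=Z/T$.

\subsection{Sheaves}\label{Subsection: Sheaves}
Cohomology means sheaf cohomology with rational coefficients. The intersection complex $\IC_X$ is placed so that it is the constant sheaf in degree $0$ on a dense open subset. Thus $\IC_X[d]$ is perverse and self-dual when $X$ is oriented of real dimension $2d$. An endomorphism of $\IC_X$ is determined by its restriction to a dense open subset. We use the following results of \cite{BBD}.
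\begin{itemize}
\item[(S1)] Let $i$ be the inclusion of the complement of a dense open set. A constructible complex $\cA$ that is perverse on this open set is its intermediate extension if and only if $i^*\cA\in{}^pD^{\leq-1}$ and $i^!\cA\in{}^pD^{\geq1}$.
\item[(S2)] (Artin vanishing) If $\alpha$ is an affine morphism of varieties, then $R\alpha_*$ preserves ${}^pD^{\leq0}$.
\item[(S3)] The direct image of an intersection complex under a projective morphism is a sum of shifted simple perverse sheaves, and it satisfies the relative hard Lefschetz theorem.
\end{itemize}

Let a compact Lie group $K$ act on a locally compact space $A$, and let $\cF$ be a $K$-equivariant complex on $A$ \cite{BL}. Denote by $\cF_K\in D^+(A/K)$ its direct image along $A\times_KEK\longrightarrow A/K$. Approximating $EK$ by compact manifolds and using proper base change gives
$$H^*(B/K,\cF_K)=H^*_K(B,\cF)$$
for every locally closed invariant subset $B\subset A$. In particular, $(\Q_A)_K=\Q$ over the orbits with finite stabilizer.

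If $W$ acts on an object $\cA$ of a derived category of sheaves, then $\cA^{\sgn}$ is the direct summand defined by the idempotent $|W|^{-1}\sum_w\sgn(w)w$.

\subsection{Algebraic quotients}\label{Subsection: Algebraic}
An \emph{algebraic $G$-space} will mean an irreducible, closed, $G_\C$-stable subvariety $N$ of $E$ or of $\PP(E)$, where $E$ is a unitary $G$-module. We give $N$ the restriction $\mu$ of the standard moment map. Let $\varpi:N^{\sst}\longrightarrow N\git G_\C$ be the algebraic quotient, with $N^{\sst}=N$ in the affine case. Kempf--Ness theory provides the following facts \cite{KirwanBook,Neeman,Schwarz,SjamaarSlices}.
\begin{itemize}
\item[(K1)] The map $X\longrightarrow N\git G_\C$ is a homeomorphism. A point of $Z$ is stable if and only if its stabilizer is finite. Both statements also hold for the product of an affine algebraic $G$-space with a projective one.
\item[(K2)] The downward gradient flow of $|\mu|^2$ is $G$-equivariant, preserves $G_\C$-orbits, and retracts $N^{\sst}$ onto $Z$.
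\item[(K3)] If $N$ is affine, then $(\varpi,\mu):N\longrightarrow(N\git G_\C)\times\g^*$ is proper.
\end{itemize}
We identify $X$ with $N\git G_\C$, and write $N_B\coloneqq\varpi^{-1}(B)$ for $B\subset X$.

\begin{proposition}\label{Proposition: Retraction}
Let $\cF$ be a $G_\C$-equivariant constructible complex on $N$. If $K\subset G$ is a closed subgroup and $B\subset X$ is locally closed, then restriction $H_K^*(N_B,\cF)\longrightarrow H_K^*(N_B\cap Z,\cF)$ is an isomorphism.
\end{proposition}

\begin{proof}
For small $\epsilon>0$, the set $N_{B,\epsilon}\coloneqq N_B\cap\{|\mu|^2\leq\epsilon\}$ is proper over $B$. By (K2), the flow retracts $N_B$ onto this set, and the fibers of the retraction are segments of flow lines. The complex $\cF$ is locally constant along these segments. Its equivariant direct images to $B$ from $N_B$ and from $N_{B,\epsilon}$ therefore agree. Now take stalks and let $\epsilon$ tend to $0$, using proper base change.
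\end{proof}

\subsection{Local models}\label{Subsection: Local}
Let $M$ be a Hamiltonian $G$-space, and let $m\in Z$ have stabilizer $H$ and symplectic slice $V$. Give $V$ a compatible unitary structure. By the local normal form theorem, an invariant neighborhood of $G\cdot m$ is isomorphic, as a Hamiltonian $G$-space, to a neighborhood of $G/H$ in a smooth affine algebraic $G$-space
$$N\cong G_\C\times_{H_\C}V;$$
see \cite{SjamaarConvexity}. We call $N$ the \emph{local model} at $m$.

It follows that $X$ is locally homeomorphic to the normal variety $V\git H_\C$. The orbit-type strata correspond to the Luna strata, and the stratum through the image of $m$ corresponds to $V^H$. All strata are symplectic, and each connected component of $X$ has one open dense stratum \cite{SL}. We use the middle perversity for this stratification. On local models it agrees with the algebraic one.

\section{The splitting theorem}\label{Section: Splitting}
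This section shows that $\IC_X$ is a direct summand of $(\Q_Z)_G$. In algebraic geometry, such statements are proved by approximating the quotient stack by a variety that is projective over $X$; see \cite{Woolf,MR,Hennecart,Kinjo}. We borrow this idea in \ref{Subsection: Auxiliary}. For a general symplectic manifold the approximating space has no natural map to $X$, so in \ref{Subsection: Nearby} we replace the direct image by a complex of nearby cycles. The proof is completed in \ref{Subsection: Splitting proof}.

\begin{definition}
Consider two complexes on $X$ whose sheaves $\cH^0$ are identified with $\Q$ over a dense open subset. A morphism between them is \emph{normalized} if it induces the identity on $\cH^0$ over such a subset.
\end{definition}

A normalized endomorphism of $\IC_X$ is the identity.

\begin{theorem}\label{Theorem: Splitting}
Let $M$ be a Hamiltonian $G$-space in which only finitely many subgroups of $T$ occur as $T$-stabilizers. Then there are normalized morphisms
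$$\IC_X\longrightarrow(\Q_Z)_G\longrightarrow\IC_X.$$
In particular, $\IC_X$ is a direct summand of $(\Q_Z)_G$.
\end{theorem}

The finiteness condition holds for local models, and for relatively compact invariant open subsets of any Hamiltonian $G$-space.

\subsection{An auxiliary variety}\label{Subsection: Auxiliary}
Write $\dim M=2n$. In every local model, $\mu(m)$ vanishes on the Lie algebra of the stabilizer of $m$. After replacing $M$ by an invariant neighborhood of $Z$, we may assume that this holds for all $m\in M$.

\begin{proposition}\label{Proposition: Auxiliary}
For each integer $c>0$, there is a smooth projective $G_\C$-variety $P$, with a rational ample linearization and corresponding moment map $\varphi$, that has the following properties:
\begin{itemize}
\item[\textup{(i)}] the complement of $P^{\sst}$ has complex codimension at least $c$;
\item[\textup{(ii)}] if the stabilizer of $(m,y)\in M\times P$ is infinite, then $\varphi(y)$ does not vanish on its Lie algebra.
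\end{itemize}
\end{proposition}

\begin{proof}
Let $E$ be a faithful, self-dual, unitary $G$-module, and set
$$P\coloneqq\PP(E^{\oplus k})\times\mathcal{O}_\lambda.$$
Here $\mathcal{O}_\lambda\cong G/T$ is the coadjoint orbit of a small, regular, rational $\lambda\in\ft^*$. Every nontrivial one-parameter subgroup of $T_\C$ has a negative weight on $E$. By the Hilbert--Mumford criterion, the non-stable locus in $\PP(E^{\oplus k})$ is therefore swept out by finitely many linear subspaces of codimension at least $k$, each preserved by a Borel subgroup. This locus has codimension at least $k-\uu$. For small $\lambda$, the product of the stable locus with $\mathcal{O}_\lambda$ is stable \cite{Reichstein}. Taking $k=c+\uu$ gives (i).

To obtain (ii), translate $y$ so that it has the form $([v],\lambda)$. The stabilizer of $(m,y)$ is then the $T$-stabilizer of $(m,[v])$. There are finitely many possibilities for its Lie algebra $\mathfrak{s}$. The restriction of $\varphi(y)$ to $\mathfrak{s}$ is that of $\lambda+\chi$, for some weight $\chi$ of $E$. It suffices to choose $\lambda$ outside finitely many proper affine subspaces of $\ft^*$.
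\end{proof}

We fix such a variety with $c=n+1$. Let $\eta\in H_G^2(P)$ be the class of its linearization.

\subsection{A complex of nearby cycles}\label{Subsection: Nearby}
Consider the spaces
$$\widetilde{\cY}\coloneqq\{(m,y,\epsilon)\in M\times P\times[0,\infty):\mu(m)+\epsilon\varphi(y)=0\}\quad\text{and}\quad\cY\coloneqq\widetilde{\cY}/G.$$
Let $j:\cY_+\longrightarrow\cY$ and $i:\cY_0\longrightarrow\cY$ be the inclusions of the loci $\epsilon>0$ and $\epsilon=0$. We have $\cY_0=(Z\times P)/G$, with a projection $p:\cY_0\longrightarrow X$. Define
$$\Psi\coloneqq Rp_*i^*Rj_*\Q\quad\text{and}\quad\Phi\coloneqq Rp_*\big((\Q_{Z\times P})_G\big).$$
By Proposition \ref{Proposition: Auxiliary}(ii), all stabilizers over $\cY_+$ are finite. Hence $j^*(\Q_{\widetilde{\cY}})_G=\Q$, and adjunction gives a morphism
$$r:\Phi\longrightarrow\Psi.$$
For the same reason, $\eta$ descends to $H^2(\cY_+)$ and defines a morphism $\eta:\Psi\longrightarrow\Psi[2]$. Set $D\coloneqq n+\dim_\C P-\dim G$.

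\begin{proposition}\label{Proposition: Nearby}
The complex $\Psi$ has the following properties.
\begin{itemize}
\item[\textup{(i)}] Near each point of $X$, it is isomorphic to $R\pi_*\Q$, where $\pi$ is a projective morphism from a $D$-dimensional variety with finite quotient singularities. This isomorphism takes $\eta$ to a $\pi$-ample class.
\item[\textup{(ii)}] It is constructible for the orbit-type stratification.
\item[\textup{(iii)}] The morphism $r$ is an isomorphism on cohomology sheaves of degree at most $2n$.
\end{itemize}
\end{proposition}

\begin{proof}
Near $x\in X$, the complexes and morphisms above depend only on an invariant neighborhood of the corresponding orbit. We may thus compute them in the local model $N$. Let
$$\pi:N'\coloneqq(N\times P)\git G_\C\longrightarrow N\git G_\C$$
be the natural projective morphism. By (K3) and the compactness of $P$, the map
$$\cY\longrightarrow(N\git G_\C)\times[0,\infty),\qquad[m,y,\epsilon]\mapsto(\varpi(m),\epsilon)$$
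is proper. It restricts to $p$ at $\epsilon=0$. By (K1), the natural map $\cY_+\longrightarrow N'\times(0,\infty)$ is a continuous bijection. It is also proper, and so is a homeomorphism. Proper base change now gives $\Psi\cong R\pi_*\Q$.

For small $\epsilon$, properness shows that the points of $\cY$ over $(x,\epsilon)$ lie in the part of $N$ that we have identified with a subset of $M$. They have finite stabilizers when $\epsilon>0$. Every semistable point of $N\times P$ over a Zariski neighborhood of $x$ is therefore stable. Over this neighborhood, $N'$ has dimension $D$ and finite quotient singularities, and $\eta$ is the class of the descended linearization. This proves (i).

The variety $N$ is the product of $V^H$ with another $G_\C$-variety, and $R\pi_*\Q$ is constant in the direction of $V^H$. This proves (ii).

Finally, let $U$ be a small open neighborhood of $x$. The composite
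$$H_G^*(N_U\times P)\longrightarrow H^*(U,\Phi)\overset{r}\longrightarrow H^*(U,\Psi)=H_G^*\big((N_U\times P)^{\sst}\big)$$
is restriction to the semistable locus. Its first arrow is an isomorphism by (K2). The semistable locus contains $N_U\times P^{\sst}$, so its complement in the manifold $N_U\times P$ has complex codimension at least $n+1$. The composite is thus an isomorphism in degrees at most $2n$, which proves (iii).
\end{proof}

\subsection{Proof of the splitting theorem}\label{Subsection: Splitting proof}

\begin{proof}[Proof of Theorem \ref{Theorem: Splitting}]
We may work on one component of $X$, of real dimension $2d\leq2n$. By Proposition \ref{Proposition: Nearby}(i) and (S3), the globally defined morphisms
$$\eta^k:{}^p\cH^{D-k}(\Psi)\longrightarrow{}^p\cH^{D+k}(\Psi),\qquad k\geq0,$$
are isomorphisms locally, and hence are isomorphisms. Deligne's Lefschetz criterion \cite{Deligne} says that this condition forces a bounded object to split into its cohomology objects, in any triangulated category with a $t$-structure. Thus
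$$\Psi\cong\bigoplus_k{}^p\cH^k(\Psi)[-k]$$
on the whole component.

Set $\cP\coloneqq{}^p\cH^d(\Psi)$, and let $o$ be the inclusion of the open stratum. Proposition \ref{Proposition: Nearby}(ii) and (iii) give $o^*\cP=\Q[d]$. Let $\cP_1$ be the image of ${}^po_!o^*\cP\longrightarrow\cP$, and let $\cP_2$ be the image of $\cP\longrightarrow{}^po_*o^*\cP$. By (S3), $\cP$ is locally the sum of $\IC_X[d]$ and a perverse sheaf supported off the open stratum. It follows that $\cP_1\longrightarrow\cP_2$ is an isomorphism, and that both objects equal $\IC_X[d]$. We obtain normalized morphisms
$$\IC_X\longrightarrow\Psi\longrightarrow\IC_X.$$
The cohomology sheaves of $\IC_X$ lie in degrees at most $n$. By Proposition \ref{Proposition: Nearby}(iii), the first morphism therefore lifts through $r$ to $\Phi$.

Since $H_G^*(P)\longrightarrow H^*(P)$ is surjective, the Leray--Hirsch theorem gives $\Phi\cong(\Q_Z)_G\otimes H^*(P)$. The summand indexed by $H^0(P)$ provides normalized morphisms in both directions between $\Phi$ and $(\Q_Z)_G$. The required morphisms are the composites
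\[\IC_X\longrightarrow\Phi\longrightarrow(\Q_Z)_G\quad\text{and}\quad(\Q_Z)_G\longrightarrow\Phi\overset{r}\longrightarrow\Psi\longrightarrow\IC_X.\qedhere\]
\end{proof}

\begin{corollary}\label{Corollary: Surjectivity}
If $M$ is compact, then every normalized morphism $(\Q_Z)_G\longrightarrow\IC_X$ induces a surjection $H_G^*(M)\longrightarrow\IH^*(X)$.
\end{corollary}

\begin{proof}
Theorem \ref{Theorem: Splitting} provides a right inverse to any such morphism. The restriction $H_G^*(M)\longrightarrow H_G^*(Z)$ is surjective by Kirwan's theorem \cite{KirwanBook}, which does not require $0$ to be a regular value.
\end{proof}

This establishes Part (ii) of the main theorem. For Part (i), we need the following equivariant form of the splitting.

\begin{corollary}\label{Corollary: Equivariant}
Under the hypothesis of Theorem \ref{Theorem: Splitting}, $\IC_{X_T}$ is a $W$-equivariant direct summand of $(\Q_{Z_T})_T$.
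\end{corollary}

\begin{proof}
Apply Theorem \ref{Theorem: Splitting} to the $T$-action, and average each of the two morphisms over $W$. The averages are still normalized, so their composite is still the identity.
\end{proof}

\section{The abelianization theorem}\label{Section: Abelianization}
We prove a vanishing result on the flag manifold in \ref{Subsection: Vanishing}, and apply it to algebraic $G$-spaces in \ref{Subsection: Algebraic case}. The theorem follows in \ref{Subsection: Main proof}. Intersection forms and nonzero levels are discussed in \ref{Subsection: Supplements}.

\subsection{A vanishing result}\label{Subsection: Vanishing}
For $\xi\in\g^*$, define
$$\widetilde{B}_\xi\coloneqq\{g\in G:\mathrm{Ad}_g^*(\xi)\big\vert_{\ft}=0\}\quad\text{and}\quad B_\xi\coloneqq T\backslash\widetilde{B}_\xi\subset T\backslash G.$$
The set $B_\xi$ is compact. It carries commuting actions of $W$ on the left and $G_\xi$ on the right. The next statement is a pointwise form of the mechanism behind \eqref{Equation: Martin} in \cite{ES,Brion}.

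\begin{proposition}\label{Proposition: Flag}
If $\xi\neq0$, then $H^*(B_\xi)^{\sgn}=0$.
\end{proposition}

\begin{proof}
We may assume that $\xi\in\ft^*$, so that $T$ acts on the right of $B_\xi$. We first claim that
\begin{equation}\label{Equation: Restriction}
H_T^*(T\backslash G)\longrightarrow H_T^*(B_\xi)
\end{equation}
is surjective. Exchanging the two copies of $T$ identifies this map with $H_T^*(G/T)\longrightarrow H_T^*(\widetilde{B}_\xi/T)$. Now $\widetilde{B}_\xi/G_\xi$ is the zero level for the $T$-action on the coadjoint orbit $G/G_\xi$. Hence $H_T^*(G/G_\xi)\longrightarrow H_T^*(\widetilde{B}_\xi/G_\xi)$ is surjective by Kirwan's theorem. The claim follows from the Leray--Hirsch theorem for $G/T\longrightarrow G/G_\xi$, since the cohomology of its fiber is generated by Chern classes of homogeneous line bundles.

The $H^*(BT)$-module $H_T^*(T\backslash G)^{\sgn}$ is free of rank one. Any of its elements of degree $2\uu$ with nonzero image in $H^{2\uu}(T\backslash G)$ is a generator. One such element is
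$$\sum_{w\in W}\sgn(w)\,w\delta,$$
where $\delta$ is the equivariant class of the identity coset. This element is supported on the $T$-fixed points. None of these lies in $B_\xi$, because $w\xi\neq0$ for all $w\in W$. The generator therefore maps to zero under \eqref{Equation: Restriction}, and $H_T^*(B_\xi)^{\sgn}=0$.

The antiinvariant part of the Serre spectral sequence has second page $H^*(BT)\otimes H^*(B_\xi)^{\sgn}$ and converges to zero. A nonzero class of least degree in $H^*(B_\xi)^{\sgn}$ would survive, so there is no such class.
\end{proof}

\begin{corollary}\label{Corollary: Support}
Let $M$ be a Hamiltonian or algebraic $G$-space, and let $\cF$ be a bounded $G$-equivariant complex on $M$. The antiinvariant part of $R\rho_*\big((\cF\vert_{Z_T})_T\big)$ is supported on $X$.
\end{corollary}

\begin{proof}
Let $m\in M$ have stabilizer $H$, and suppose that $\xi\coloneqq\mu(m)\neq0$. Since $(G\cdot m)\cap Z_T=\widetilde{B}_\xi/H$, the stalk at the orbit of $m$ has cohomology
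$$H_T^*(\widetilde{B}_\xi/H,\cF)=H_H^*(B_\xi,\cF_m).$$
This is the limit of a $W$-equivariant spectral sequence with second page
$$H^*\big(BH,H^*(B_\xi)\otimes H^*(\cF_m)\big),$$
on which $W$ acts through $H^*(B_\xi)$. Now apply Proposition \ref{Proposition: Flag}.
\end{proof}

\subsection{The algebraic case}\label{Subsection: Algebraic case}
For a Hamiltonian or algebraic $G$-space $M$, consider the complex
$$\cK\coloneqq(R\rho_*\IC_{X_T})^{\sgn}[2\uu]$$
on $M/G$. Let $X^{\mathrm{fin}}\subset X$ be the open set of orbits of smooth points with finite stabilizer. The space $X_T$ is an orbifold near $\rho^{-1}(X^{\mathrm{fin}})$, so $\IC_{X_T}=\Q$ there. The fibers of $\rho$ over $X^{\mathrm{fin}}$ have the form $(T\backslash G)/H$ with $H$ finite. Since $G$ is connected, $H$ acts trivially on $H^*(T\backslash G)$. Integration over $T\backslash G$ thus gives a canonical isomorphism
\begin{equation}\label{Equation: Generic}
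\cK\big\vert_{X^{\mathrm{fin}}}\cong\Q.
\end{equation}

Now let $N$ be an algebraic $G$-space. Its $G_\C$-semistable locus determines an open subvariety $X_T^\circ\coloneqq N^{\sst}\git T_\C$ of $X_T$, together with a surjective affine morphism
$$\alpha:X_T^\circ\longrightarrow X.$$
The set $Z/T$ is closed in $X_T^\circ$, and the maps $\alpha$ and $\rho$ agree on it.

\begin{proposition}\label{Proposition: Algebraic}
Let $N$ be an algebraic $G$-space with a stable point. Suppose that $\IC_{X_T}$ is a $W$-equivariant direct summand of $(\IC_N\vert_{Z_T})_T$. Then $\cK$ is supported on $X$, and
$$\cK\big\vert_X\cong(R\alpha_*\IC_{X_T^\circ})^{\sgn}[2\uu]\cong\IC_X.$$
\end{proposition}

\begin{proof}
The claim about the support follows from Corollary \ref{Corollary: Support}. We henceforth regard $\cK$ as a complex on $X$. Set $d\coloneqq\dim_\C X$. Since there is a stable point, we have $\dim_\C X_T=d+2\uu$. Hence
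$$\cK[d]=\big(R\rho_*\IC_{X_T}[\dim_\C X_T]\big)^{\sgn}.$$
The map $\rho$ is proper, $W$ preserves the orientation of $X_T$, and the sign character is its own dual. It follows that $\cK[d]$ is Verdier self-dual.

Let $Y\subset X$ be a closed subvariety, and let $\alpha_Y:\alpha^{-1}(Y)\longrightarrow Y$ be the restriction of $\alpha$. For $\cA\in D^+(X_T)$, restriction from $\alpha^{-1}(Y)$ to $\rho^{-1}(Y)$ defines a morphism
\begin{equation}\label{Equation: Comparison}
R\alpha_{Y*}\big(\cA\big\vert_{\alpha^{-1}(Y)}\big)\longrightarrow(R\rho_*\cA)\big\vert_Y,
\end{equation}
which is natural in $\cA$. Take $\cA=(\IC_N\vert_{Z_T})_T$. Over an open set $U\subset Y$, the morphism \eqref{Equation: Comparison} induces the second arrow in
$$H_T^*(N_U,\IC_N)\longrightarrow H_T^*(N_U\cap Z_T,\IC_N)\longrightarrow H_T^*(N_U\cap Z,\IC_N).$$
The first arrow is an isomorphism by Proposition \ref{Proposition: Retraction} for the $T$-action. The composite is an isomorphism by the same proposition for the $G$-action. Thus \eqref{Equation: Comparison} is an isomorphism for this $\cA$, and hence for its summand $\IC_{X_T}$. The case $Y=X$ gives the first asserted isomorphism, and shows that $\cK$ is algebraically constructible.

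Now let $i:Y\longrightarrow X$ be the complement of a smooth, dense, Zariski-open subset of $X^{\mathrm{fin}}$. The closed subvariety $\alpha^{-1}(Y)$ is nowhere dense in $X_T^\circ$. By (S1), the restriction of $\IC_{X_T}[d+2\uu]$ to it lies in ${}^pD^{\leq-1}$. Since $\alpha_Y$ is affine, (S2) and \eqref{Equation: Comparison} give
$$i^*\cK[d]\in{}^pD^{\leq-1}.$$
Self-duality then gives $i^!\cK[d]\in{}^pD^{\geq1}$. By \eqref{Equation: Generic} and (S1), we conclude that $\cK\cong\IC_X$.
\end{proof}

\subsection{Proof of the abelianization theorem}\label{Subsection: Main proof}
We return to Hamiltonian $G$-spaces. The moment map need not be proper.

\begin{theorem}\label{Theorem: Abelianization}
Let $M$ be a Hamiltonian $G$-space, and suppose that the points with finite stabilizer are dense in $\mu^{-1}(0)$. Then $(R\rho_*\IC_{X_T})^{\sgn}$ is supported on $X$ and is canonically isomorphic to $\IC_X[-2\uu]$. Consequently,
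$$\IH^{k+2\uu}(M\sll{0}T)^{\sgn}\cong\IH^k(M\sll{0}G)\quad\text{and}\quad\IH_c^{k+2\uu}(M\sll{0}T)^{\sgn}\cong\IH_c^k(M\sll{0}G).$$
\end{theorem}

\begin{proof}
Each $G$-orbit has a relatively compact invariant neighborhood. Applying Corollaries \ref{Corollary: Equivariant} and \ref{Corollary: Support} to such neighborhoods shows that $\cK$ is supported on $X$.

Near a point of $X$, the complex $\cK$ can be computed in the local model $N$. Our density hypothesis and (K1) show that $N$ has a stable point. As $N$ is smooth, Corollary \ref{Corollary: Equivariant} supplies the other hypothesis of Proposition \ref{Proposition: Algebraic}. Thus $\cK$ is locally isomorphic to $\IC_X$.

The conditions in (S1) are local. Up to the usual shift, $\cK$ is therefore the intermediate extension of its restriction to $X^{\mathrm{fin}}$. It follows that \eqref{Equation: Generic} extends uniquely to an isomorphism $\cK\cong\IC_X$. The last assertions follow on taking cohomology, since $\rho$ is proper.
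\end{proof}

If $M$ is compact and connected, then $X$ is connected \cite{KirwanBook} and has one open dense stratum. The hypothesis of Theorem \ref{Theorem: Abelianization} then holds as soon as a single point of $Z$ has finite stabilizer.

\subsection{Intersection forms and other levels}\label{Subsection: Supplements}
Orient $X$ and $X_T$ by the symplectic forms on their open strata. Write $\vartheta$ for the isomorphisms in Theorem \ref{Theorem: Abelianization}. The next result extends Martin's integration formula \cite{Martin} and completes the proof of the main theorem.

\begin{proposition}
In the setting of Theorem \ref{Theorem: Abelianization}, suppose that $X$ is connected. Let $H$ be a generic stabilizer on $Z$, and let $h$ be the order of its image in the adjoint group. Then
$$\langle\vartheta(a),\vartheta(b)\rangle_X=(-1)^{\uu}|W|h\,\langle a,b\rangle_{X_T}$$
for all $a\in\IH^*(X_T)^{\sgn}$ and $b\in\IH_c^*(X_T)^{\sgn}$.
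\end{proposition}

\begin{proof}
Write $\dim X=2d$. Both pairings come from morphisms between $\IC_X[d]$ and its dual. They are therefore proportional, and the constant can be found near a generic point of $X$. We may thus take $M=T^*(G/H)\times\C^d$, in which case
$$X=\C^d\quad\text{and}\quad X_T=\big(T^*(T\backslash G)\big)/H\times\C^d.$$
The zero section of $T^*(T\backslash G)$ has self-intersection $s\coloneqq(-1)^{\uu}|W|$. Its compactly supported dual class $z$ is antiinvariant, and $\int_{T\backslash G}z=s$. The class $z/s$ therefore corresponds to $1$ under \eqref{Equation: Generic}, and has self-intersection $1/s$. The group $H$ acts effectively through a quotient of order $h$. After dividing by $H$, the self-intersection becomes $1/(sh)$.
\end{proof}

Now let $\xi\in\ft^*$ be arbitrary. Let $W_\xi$ and $\uu_\xi$ be the Weyl group and the number of positive roots of $G_\xi$. The preimage $M_\xi\subset M$ of a small ball around $\xi$ in $\g_\xi^*$ is a Hamiltonian $G_\xi$-space, by the symplectic cross-section theorem \cite{GS}. Its quotient for the moment map $\mu-\xi$ is $M\sll{\xi}G$. Theorem \ref{Theorem: Abelianization} then has the following consequence.

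\begin{corollary}\label{Corollary: Levels}
If the points with finite stabilizer are dense in $\mu^{-1}(\xi)$, then
$$\IH^k(M\sll{\xi}G)\cong\IH^{k+2\uu_\xi}(M_\xi\sll{\xi}T)^{\sgn},$$
where $\sgn$ refers to $W_\xi$.
\end{corollary}

At the levels considered in \cite{CW}, the group $W_\xi$ is trivial and the two quotients coincide as spaces.

\section{Generalization to singular varieties}\label{Section: Singular}
Proposition \ref{Proposition: Algebraic} does not require $N$ to be smooth. We now verify its splitting hypothesis for every algebraic $G$-space with a stable point, and keep track of Hodge structures.

\begin{theorem}\label{Theorem: Singular}
Let $N$ be an irreducible affine $G_\C$-variety, or an irreducible projective $G_\C$-variety with an ample linearization. If $N$ has a stable point, then there are canonical isomorphisms of mixed Hodge structures
$$\IH^{k+2\uu}(N\git T_\C)^{\sgn}\cong\IH^k(N\git G_\C)(-\uu).$$
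\end{theorem}

\begin{proof}
Embed $N$ as an algebraic $G$-space, and let $N_1\subset N$ be the $T_\C$-semistable locus. The construction in Proposition \ref{Proposition: Auxiliary} uses only the finiteness of the set of stabilizers. Apply it to the $T$-action on $N$, with $c>\dim_\C N$. Take the quotient of $N_1\times P$ over each affine open subset of $X_T$, using the linearization of $P$. This gives a projective morphism
$$\pi:N'\coloneqq(N_1\times P)\git T_\C\longrightarrow X_T.$$
The identity component of the stabilizer of a semistable point acts trivially on the fiber of the linearization. By Proposition \ref{Proposition: Auxiliary}(ii), all such stabilizers are finite. The intersection complex of $(N_1\times P)^{\sst}$ therefore descends to $\IC_{N'}$.

By Proposition \ref{Proposition: Retraction} and the Leray--Hirsch theorem, restriction to the semistable locus defines a morphism
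$$(\IC_N\vert_{Z_T})_T\otimes H^*(P)\longrightarrow R\pi_*\IC_{N'}.$$
Removing a closed subvariety of codimension at least $c$ does not change intersection cohomology in degrees below $c$, by (S1). The morphism is thus an isomorphism on cohomology sheaves in these degrees. By (S3), there are normalized morphisms $\IC_{X_T}\longrightarrow R\pi_*\IC_{N'}\longrightarrow\IC_{X_T}$. Lift the first of these and use the summand indexed by $H^0(P)$, as in Section \ref{Subsection: Splitting proof}. We obtain normalized morphisms
$$\IC_{X_T}\longrightarrow(\IC_N\vert_{Z_T})_T\longrightarrow\IC_{X_T}.$$
Averaging them over $W$ verifies the hypothesis of Proposition \ref{Proposition: Algebraic}.

That proposition gives the desired isomorphisms of vector spaces, and factors them as
$$\IH^{k+2\uu}(X_T)^{\sgn}\overset{\cong}\longrightarrow\IH^{k+2\uu}(X_T^\circ)^{\sgn}\overset{\cong}\longrightarrow\IH^k(X).$$
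The first arrow is restriction to an open subvariety, and so respects Hodge structures. The second comes from $(R\alpha_*\IC_{X_T^\circ})^{\sgn}[2\uu]\cong\IC_X$. The left-hand side underlies a complex of mixed Hodge modules \cite{Saito}. The conditions in (S1) can be checked on underlying complexes, so this is the intermediate extension of its generic part. That part is the constant variation $H^{2\uu}(T_\C\backslash G_\C)=\Q(-\uu)$.
\end{proof}

\section{Application to linear quotients}\label{Section: Linear}
We close by making Theorem \ref{Theorem: Abelianization} explicit for representations. This case includes the local models of Section \ref{Subsection: Local}, the quotients of projective spaces, and moduli spaces of quiver representations.

\subsection{The weight polyhedron}
Let $V$ be a unitary $G$-module, and let $\theta\in\g^*$ be a character of $G$. Index an orthonormal weight basis of $V$ by the set $I$ of pairs $(\chi,j)$, where $\chi$ is a weight and $1\leq j\leq\dim V_\chi$. Let $W$ act on $I$ by $w(\chi,j)=(w\chi,j)$. Normalize the moment map so that $\mu_T(v)=\sum|v_{\chi,j}|^2\chi$. Then $V\sll{\theta}T$ is the toric variety of the $W$-invariant polyhedron
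$$\Pi\coloneqq\Big\{x\in\R_{\geq0}^I:\sum x_{\chi,j}\,\chi=\theta\Big\}.$$
For a nonempty face $F\subset\Pi$, write $L_F$ for the linear subspace parallel to $F$.

Fix $w\in W$. We attach a polynomial $g_F^w(q)$ to each nonempty $w$-stable face $F$, by descending induction. Set $g_\Pi^w=1$. For $F\neq\Pi$, require that $\deg g_F^w<\frac12\operatorname{codim}F$ and
\begin{equation}\label{Equation: Recursion}
q^{\operatorname{codim}F}g_F^w(q^{-1})=\sum_{F'\supset F,\ wF'=F'}\det\big(q-w\,\big\vert\,L_{F'}/L_F\big)\,g_{F'}^w(q).
\end{equation}
The degree bound shows that there is at most one solution, and the proof below shows that there is one. For $w=1$ these are Stanley's $g$-polynomials \cite{Stanley}. Equivariant recursions of this kind are studied in \cite{Proudfoot}.

\subsection{A formula for the intersection Betti numbers}

\begin{theorem}\label{Theorem: Linear}
Suppose that some point of $\mu^{-1}(\theta)\subset V$ has finite stabilizer. Then $\IH_c^*(V\sll{\theta}G)$ vanishes in odd degrees, and
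$$\sum_k\dim\IH_c^{2k}(V\sll{\theta}G)\,q^k=\frac{q^{-\uu}}{|W|}\sum_{w\in W}\sgn(w)\sum_{wF=F}\det\big(q-w\,\big\vert\,L_F\big)\,g_F^w(q).$$
\end{theorem}

\begin{proof}
The variety $V\sll{\theta}G$ is irreducible, and its stable locus is open and nonempty. Theorem \ref{Theorem: Abelianization} therefore applies to the moment map $\mu-\theta$. It remains to compute the graded trace of $w$ on $\IH_c^*(V\sll{\theta}T)$.

A lift of $w$ to $G$ differs from the permutation of our basis by an element of $\prod_\chi\operatorname{U}(V_\chi)$. This group is connected, and so acts trivially on intersection cohomology. We may thus let $w$ act by the permutation, which is a toric automorphism.

The toric variety $V\sll{\theta}T$ is projective over an affine cone. Its intersection cohomology and the stalks of its intersection complex are therefore even and pure of Tate type \cite{DL,Fieseler}. We may hence compute graded traces as alternating traces in which weight $2k$ contributes $q^k$. Such traces are additive over torus orbits. The orbits correspond to the nonempty faces $F$, and only the $w$-stable ones contribute. The trace on the compactly supported cohomology of such an orbit is $\det(q-w\mid L_F)$.

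The cohomology sheaves of the intersection complex are constant along each orbit. Let $g_F^w$ be the graded trace on their stalks. The trace on $\IH_c^*(V\sll{\theta}T)$ is then the inner sum in the theorem. Now apply the same computation to the affine toric variety transverse to the orbit of $F$. Its intersection cohomology is the stalk along that orbit, so Poincar\'e duality gives \eqref{Equation: Recursion}. The degree bound is the support condition in (S1). Averaging against the sign character and shifting degrees by $2\uu$ completes the proof.
\end{proof}

\begin{remark}
For binary quartics, take $G=\operatorname{SU}(2)\times\operatorname{U}(1)$ and $V=\operatorname{Sym}^4\C^2$. Let the circle act by scalars, and let $\theta$ be its defining character. Then $\Pi$ is a pyramid over a square, and the nontrivial element $w\in W$ reflects the square in a diagonal. The apex has $g^1=1+q$ and $g^w=1-q$, while all other polynomials $g_F$ equal $1$. The inner sums are $1+2q+2q^2+q^3$ and $1+q^3$. Theorem \ref{Theorem: Linear} returns $1+q$, the Poincar\'e polynomial of the moduli space $\PP^1$.
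\end{remark}

\end{document}
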